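# The Rouquier dimension of singular curves and of Fukaya categories of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orlov proved that the derived category of a smooth curve has Rouquier dimension one. We determine the dimension for every reduced complex curve with planar singularities: it is one if all singularities are of type ADE, and two otherwise. In particular it is one for every stable curve. We also prove that the singularity category of a minimally elliptic surface singularity has dimension one. It follows that the split-closed Fukaya category of a closed surface of genus at least two has dimension one.

## 1. Introduction

For an object $E$ of a triangulated category $\mathcal T$, let $\langle E\rangle_n$ consist of the direct summands of objects built from finite sums of shifts of $E$ using at most $n-1$ cones. The *Rouquier dimension* $\operatorname{Rdim}\mathcal T$ is the least $d$ such that $\mathcal T=\langle E\rangle_{d+1}$ for some $E$ [Ro].

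A *curve* is a reduced quasi-projective scheme of pure dimension one over a field. We write $\operatorname{Rdim}C$ for $\operatorname{Rdim}D^b(\operatorname{coh}C)$, and $D_{sg}$ for the quotient of $D^b$ by the perfect complexes.

### Known results

Rouquier [Ro] proved that $\operatorname{Rdim}C\ge1$, and Orlov [Or] proved equality for smooth curves. Burban and Drozd [BD1] recorded the case of singular projective curves as open. The best results I know of are these.

* Burban, Drozd and Gavran [BDG] gave upper bounds depending on the singularities. For curves with nodes and cusps the bound is $2$; see also Lank and Olander [LO].
* Burban and Drozd [BD2] obtained the value $1$ for tame projective curves, whose singular members are chains and cycles of projective lines. Hanlon and Hicks [HH] gave another proof for cycles.
* The value $1$ is known for affine nodal curves [LO]. Orbifold curves are treated in [BGR].

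These results leave the value undetermined even for projective nodal curves of arithmetic genus two.

### New results

**Theorem A.** *Let $C$ be a curve over any field. If every local ring of $C$ has finite Cohen–Macaulay type, then $\operatorname{Rdim}C=1$.*

We prove the upper bound for noncommutative orders as well (Theorem 3.1).

**Theorem B.** *Let $C$ be a complex curve.*

1. *If $C$ is Gorenstein, then $\operatorname{Rdim}C=1$ if and only if all its singularities are of type ADE.*
2. *If all singularities of $C$ are planar and at least one is not of type ADE, then $\operatorname{Rdim}C=2$.*

This determines the dimension of every reduced curve on a smooth complex surface. We do not compute it for non-planar curves of infinite Cohen–Macaulay type.

**Theorem C.** *If $R$ is the complete local ring of a minimally elliptic complex surface singularity, then $\operatorname{Rdim}D_{sg}(R)=1$.*

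**Corollary D.** *Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$. Let $D^\pi\mathcal F(\Sigma_g)$ be its split-closed derived Fukaya category over $\mathbb C$, as in [Se, Ef]. Then $\operatorname{Rdim}D^\pi\mathcal F(\Sigma_g)=1$.*

The earlier general upper bounds for these categories involve Loewy lengths or multiplicities [BFK, DT], or lengths of relations among Dehn twists [BFK]. For $\Sigma_g$ they grow with $g$. Bounds for rational singularities are in [Ha], and bounds for wrapped Fukaya categories are in [BC, HHL].

### Method

Orlov cuts a vector bundle at a fixed slope of its Harder–Narasimhan filtration. He resolves the upper part by fixed bundles of low degree and coresolves the lower part by fixed bundles of high degree. He then fits both resolutions into one cone.

His proof uses that every complex is the sum of its cohomology sheaves, which fails on a singular curve. We make his cut inside a complex of very negative sheaves, and replace the splitting by a factorization lemma. Theorem B also uses cluster tilting on a finite cover. Theorem C applies the first half of Orlov's construction on a resolution of the singularity.

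We need one formal fact, and its dual.

**Lemma 1.1.** *Let $Q\xrightarrow{q}X\xrightarrow{u}Y\xrightarrow{\partial}Q[1]$ be a triangle with $Q\in\langle E\rangle_1$. If $u$ factors through an object of $\langle E\rangle_1$, then $X\in\langle E\rangle_2$.*

*Proof.* Write $u=\beta\alpha$ with $\beta\colon P\to Y$ and $P\in\langle E\rangle_1$. Complete $\partial\beta$ to a triangle $Q\xrightarrow{q'}X'\to P\to Q[1]$. Choose a morphism $(1,\rho,\beta)$ from it to the given triangle. Since $\partial\beta\alpha=0$, the map $\alpha$ lifts to $\sigma\colon X\to X'$. Then $u(1-\rho\sigma)=0$, so $1-\rho\sigma=q\tau=\rho q'\tau$ for some $\tau$. Thus $\rho$ has a section. ∎

## 2. Uniform estimates

Let $\mathcal O=\mathcal O_{\mathbb P^1}$, over any field. Let $\mathcal A$ be a coherent torsion-free $\mathcal O$-algebra with semisimple generic fibre. The main example is $\mathcal A=\varphi_*\mathcal O_C$ for a finite map $\varphi\colon C\to\mathbb P^1$ from a projective curve. In that case $\operatorname{coh}\mathcal A=\operatorname{coh}C$.

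A *lattice* is a coherent $\mathcal A$-module that is torsion-free over $\mathcal O$. It is *locally in* $\operatorname{add}G$ if each of its stalks is a summand of a finite sum of copies of the stalk of $G$.

We write $\mathcal H^i$ for cohomology sheaves. For $X,Y\in D=D^b(\operatorname{coh}\mathcal A)$, the $\mathcal O$-modules $\mathcal Ext^i(X,Y)$ are coherent. The local-to-global spectral sequence gives a natural exact sequence

$$0\to H^1(\mathcal Ext^{i-1}(X,Y))\to\operatorname{Hom}(X,Y[i])\to H^0(\mathcal Ext^i(X,Y))\to0.\tag{1}$$

For a coherent $\mathcal O$-module $F$, write

* $F\ge a$ if $H^1(F(-a-1))=0$, that is, $F$ is a sum of a torsion sheaf and bundles $\mathcal O(j)$ with $j\ge a$;
* $F\le a$ if $H^0(F(-a-1))=0$, that is, $F$ is a sum of bundles $\mathcal O(j)$ with $j\le a$.

Both conditions are closed under extensions. The second passes to subsheaves. The first passes to the target of any generically surjective map. If $F\ge0$, then $H^1(F)=0$, the sheaf $F$ is globally generated, and

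$$H^0(F)\otimes H^0(\mathcal O(j))\to H^0(F(j))\ \text{ is surjective for all } j\ge0.\tag{2}$$

Fix a lattice $G$ having $\mathcal A$ as a direct summand, and put $\mathcal A^*=\mathcal Hom_{\mathcal O}(\mathcal A,\mathcal O)$. Fix an integer $c\ge1$ such that

$$G\ge-c,\qquad G\le c,\qquad\mathcal End(G)\ge-c,$$

and such that $\mathcal A^*$ embeds in $\mathcal A(c)^s$ for some $s$. The last condition holds for large $c$ because the generic fibre is semisimple. Note that $\mathcal A^*\le c$.

For a lattice $W$, an object $Y\in D$ and a submodule $N\subset\mathcal H^0(Y)$, let

$$\mathcal E_N(W,Y)\subset\mathcal Ext^0(W,Y)$$

be the subsheaf of sections whose induced map $W\to\mathcal H^0(Y)$ generically lands in $N$.

**Lemma 2.1.** *If $W\le a$ and $N\ge b$, then $\mathcal E_N(W,Y)\ge b-a-c$.*

*Proof.* An $\mathcal O$-linear embedding $W\subset\mathcal O(a)^r$ gives $\mathcal A$-linear embeddings $W\subset\mathcal A^*(a)^r\subset\mathcal A(a+c)^{rs}$. Restriction to $W$ gives a map $N(-a-c)^{rs}\to\mathcal E_N(W,Y)$. It is generically surjective by semisimplicity. ∎

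**Lemma 2.2 (the cut).** *Every coherent $\mathcal A$-module $H$ has a submodule $N$ with $N\ge-2c$ and $H/N\le c$.*

*Proof.* Choose $N\subset H$ with maximal Euler characteristic. This is possible because $\chi(N)\le h^0(H)$.

If $H/N\le c$ fails, there is a nonzero map $\mathcal A(c+1)\to H/N$. Its image is $\ge1$, so it has $\chi>0$. This contradicts maximality.

If $N\ge-c-1$ fails, Serre duality gives a nonzero $\mathcal O$-linear map $N\to\mathcal O(-c-2)$. Hence there is a nonzero $\mathcal A$-linear map $N\to\mathcal A^*(-c-2)$. Its image is $\le-2$, so it has $\chi<0$. Its kernel then contradicts maximality. ∎

**Lemma 2.3 (factorization).** *Let $W\le a$ be a lattice locally in $\operatorname{add}G$. Let $f\colon W\to Y$ be a morphism in $D$. If the image of $\mathcal H^0(f)$ lies in a submodule $N\ge a+5c$ of $\mathcal H^0(Y)$, then $f$ factors through $G(a+2c)^r$ for some $r$.*

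*Proof.* Put $b=a+2c$ and $F=\mathcal Hom(W,G(b))$. By Lemma 2.1, $F\ge0$. A basis of $H^0(F)$ defines $\iota\colon W\to G(b)^r$. As $F$ is globally generated, every map of stalks $W_x\to G_x$ factors through $\iota_x$. So $\iota$ is a locally split injection, and its cokernel $W'$ is locally in $\operatorname{add}G$.

Consider the exact sequence

$$0\to\mathcal Hom(W',G(b))\to\mathcal End(G)^r\to F\to0.$$

After twisting by $c-1$, the last map is surjective on $H^0$ by (2), and the middle term has no $H^1$. Thus $\mathcal Hom(W',G(b+c))\ge0$. Its global sections embed $W'$ in a sum of copies of $G(b+c)$, so $W'\le a+4c$.

The extension class $\varepsilon\colon W'[-1]\to W$ is locally zero. By (1), it lies in $H^1(\mathcal Hom(W',W))$. The map $\mathcal Hom(W',W)\to\mathcal Ext^0(W',Y)$ induced by $f$ factors through $\mathcal E_N(W',Y)$, which is $\ge0$ by Lemma 2.1. Hence $f\varepsilon=0$, and $f$ factors through $\iota$. ∎

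Now let $X\in D$ and $n\in\mathbb Z$. Choose a finite interval $I\subset\mathbb Z$ containing $i$ and $i+1$ whenever $\mathcal H^i(X)\ne0$. For $i\in I$, choose

* a direct summand $G_i$ of $G$ that has $\mathcal A$ as a direct summand;
* a submodule $N^i\subset\mathcal H^i(X)$ with torsion-free quotient and $N^i\ge n+2c$.

The torsion submodule is an allowed choice of $N^i$ for every $n$. Let $V^i$ be the finite-dimensional space of morphisms $G_i(n)\to X[i]$ whose image on cohomology lies in $N^i$. Evaluation gives a triangle

$$Q=\bigoplus_{i\in I}V^i\otimes G_i(n)[-i]\longrightarrow X\longrightarrow Y\longrightarrow Q[1].\tag{3}$$

**Lemma 2.4 (approximation).** *The triangle (3) has the following properties.*

(a) *For $i\in I$, every morphism of stalks $(G_i)_x\to X_x[i]$ with image in $N^i_x$ factors through $Q_x[i]$. The image of $\mathcal H^i(Q)\to\mathcal H^i(X)$ is $N^i$.*

(b) *$\mathcal H^i(Y)\ge n-c$ for all $i$.*

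(c) *Let $i\in I$, and let $Z\le n-2c$ be a lattice locally in $\operatorname{add}G_i$. Every morphism $Z\to X[i]$ with image in $N^i$ factors through $Q[i]$.*

*Proof.* (a) The sheaf $\mathcal E_{N^i}(G_i(n),X[i])$ is $\ge0$ by Lemma 2.1. By (1), $V^i$ surjects onto its global sections, so $V^i$ generates its stalks. This proves the first claim. The second follows by restricting to the summand $\mathcal A$.

(b) Let $K^i=\ker(\mathcal H^i(Q)\to\mathcal H^i(X))$. Using the summand $\mathcal A$ of $G_i$, we see that $\mathcal H^i(Q)(-n)\to N^i(-n)$ is surjective on $H^0$. By (2), it remains so after twisting by $c-1$. Since $\mathcal H^i(Q)\ge n-c$, we get $K^i\ge n-c$.

A class in $H^1(\mathcal H^i(X)(-n))$ is, by (1), a morphism $\mathcal A(n)\to X[i+1]$ that is zero on cohomology. It extends by zero to an element of $V^{i+1}$, so it dies in $Y$. Thus

$$H^1(\mathcal H^i(X)(j-n))\to H^1(\mathcal H^i(Y)(j-n))$$

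is zero for $j=0$. Multiplication by a nonzero section of $\mathcal O(j)$ is surjective on $H^1$, so the map is zero for all $j\ge0$. Take $j=c-1$ and apply the right exact functor $H^1$ to the corresponding twist of

$$\mathcal H^i(X)\to\mathcal H^i(Y)\to K^{i+1}\to0.$$

This gives (b).

(c) The composite $Z\to Y[i]$ is locally zero by (a). By (b) and Lemma 2.1, $\mathcal Ext^{i-1}(Z,Y)\ge0$. So the composite is zero by (1). ∎

## 3. Finite Cohen–Macaulay type

**Theorem 3.1.** *Suppose every lattice is locally in $\operatorname{add}G$. Then*

$$D^b(\operatorname{coh}\mathcal A)=\langle G(-8c)\oplus G(-4c)\oplus G(3c)\oplus G(7c)\rangle_2.$$

*Proof.* Let $X$ have cohomology in degrees $[l,h]$. Put $I=[l-1,h+1]$ and $G_i=G$. By Lemma 2.2, choose $N^i\subset\mathcal H^i(X)$ with $N^i\ge-2c$ and $\mathcal H^i(X)/N^i\le c$.

*Step 1: one cone.* Apply construction (3) twice.

* Let $q_+\colon Q_+\to X$ be given by the submodules $N^i$ and $n=-4c$.
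* Let $q_-\colon Q_-\to X$ be given by the torsion submodules and $n=7c$.

Call their cones $Y_+$ and $Y_-$. Form the triangle

$$Q_+\oplus Q_-\to X\xrightarrow{u}Y\xrightarrow{(\partial_+,\partial_-)}Q_+[1]\oplus Q_-[1].$$

By Lemma 1.1, it suffices to factor $u$ through a sum of shifts of $G(-8c)$ and $G(3c)$.

Computing with mapping cones gives triangles $Y_\pm\to Y\xrightarrow{\partial_\mp}Q_\mp[1]$. The map $Q_-\to Y_+$ is zero on cohomology, because $N^i$ contains the torsion of $\mathcal H^i(X)$. So $\mathcal H^i(Y)$ is an extension of $\mathcal H^{i+1}(Q_-)$ by $\mathcal H^i(Y_+)$. Also, $L^i:=\ker\mathcal H^i(\partial_+)$ is a quotient of $\mathcal H^i(Y_-)$. Lemma 2.4(b) therefore gives

$$\mathcal H^i(Y)\ge-5c,\qquad L^i\ge6c.\tag{4}$$

*Step 2: cutting the complex.* Represent $X$ by a complex of lattices $X^i\le-10c$ in degrees $[l-1,h]$. To get one, resolve $X$ by sums of modules $\mathcal A(-m)$ with $m\ge11c$. Then truncate, placing the boundaries of degree $l$ in degree $l-1$.

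Let $B^i\subset X^i$ be the boundaries, and let $Z^i$ be the preimage of $N^i$ in the cycles. Put $W^i=X^i/Z^i$. Then $B^i\subset Z^i$, and both are $\le-10c$. The exact sequence

$$0\to\mathcal H^i(X)/N^i\to W^i\to B^{i+1}\to0$$

shows that $W^i\le c$. All three modules are lattices, so they are locally in $\operatorname{add}G$.

The complexes $B$, $Z$ and $W$ have zero differential, and there is a triangle

$$Z\xrightarrow{j}X\xrightarrow{w}W\xrightarrow{\delta}Z[1].$$

Let $b\colon B\to Z$ be the inclusion. The differential of $X$ induces $p\colon W\to B[1]$. Choose its sign so that $\delta$ and $b[1]p$ agree on cohomology sheaves.

*Step 3: factoring $u$.* Lemma 2.4(c) gives morphisms

$$s\colon Z\to Q_+,\quad q_+s=j,\qquad\text{and}\qquad t\colon B\to Q_-,\quad q_-t=jb.$$

The second exists because $jb$ is zero on cohomology.

Extend $(s,0)$ and $1_X$ to a morphism of triangles. This gives $f\colon W\to Y$ with

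$$fw=u,\qquad\partial_+f=s[1]\delta.$$

The map $(sb,-t)\colon B\to Q_+\oplus Q_-$ becomes zero in $X$. So there is $g\colon B[1]\to Y$ with $\partial_+g=(sb)[1]$. Now

$$\partial_+(f-gp)=s[1]\,(\delta-b[1]p)$$

is zero on cohomology. Thus $f-gp$ maps $W^i$ into $L^i$.

Apply Lemma 2.3 in each degree, using (4). With $a=c$, it shows that $f-gp$ factors through a sum of shifts of $G(3c)$. With $a=-10c$, it shows that $g$ factors through a sum of shifts of $G(-8c)$. Since

$$u=(f-gp)w+gpw,$$

the theorem follows. ∎

**Proof of Theorem A.** Compactify $C$ by adding regular points. Restriction to an open subscheme is essentially surjective on $D^b(\operatorname{coh})$, so we may assume that $C$ is projective. Choose a finite map to $\mathbb P^1$.

At each singular point there are finitely many indecomposable torsion-free modules. Extend each to a torsion-free sheaf on $C$, and let $G$ be the sum of these sheaves and $\mathcal O_C$. Every lattice is then locally in $\operatorname{add}G$, because this condition can be checked at the points of $C$. Theorem 3.1 gives $\operatorname{Rdim}C\le1$. The reverse inequality is Rouquier's. ∎

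## 4. Planar singularities

**Theorem 4.1.** *A complex curve $C$ with planar singularities has $\operatorname{Rdim}C\le2$.*

As above, we may assume that $C$ is projective.

### Reduction to smooth components

A general linear projection $C\to\mathbb P^1$ is finite. At each singular point, it pulls a local parameter back to an element outside the square of the maximal ideal. Its fibres therefore have embedding dimension at most one.

Choose a finite Galois cover $\Gamma\to\mathbb P^1$ by a smooth connected curve whose function field contains those of all components of $C$. Put $C'=C\times_{\mathbb P^1}\Gamma$. This scheme is finite and flat over $\Gamma$, and its generic fibre is a product of copies of $\mathbb C(\Gamma)$. So $C'$ is reduced, and each of its components maps isomorphically to $\Gamma$. Its embedding dimensions are at most two.

For $\psi\colon C'\to C$, the trace splits $\mathcal O_C\to\psi_*\mathcal O_{C'}$. Every $X$ is thus a summand of $\psi_*\psi^*X$, and $\operatorname{Rdim}C\le\operatorname{Rdim}C'$. From now on we assume that the components $C_1,\dots,C_m$ of $C$ are smooth.

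### Local properties

Define

$$G_i=\bigoplus_{j=1}^m\mathcal O_{C_1\cup\dots\cup C_j}\quad(i\text{ even}),\qquad G_i=\bigoplus_{j=1}^m\mathcal O_{C_j\cup\dots\cup C_m}\quad(i\text{ odd}),$$

and put $T_i=G_i[-i]$. Each $G_i$ has $\mathcal O_C$ as a summand.

We use the following theorem of Burban, Iyama, Keller and Reiten [BIKR, §4].

> Let $S=\mathbb C[[x,y]]$, and let $R=S/(f_1\cdots f_r)$ be reduced, with all $f_j\in(x,y)\setminus(x,y)^2$. Put $U=\bigoplus_jS/(f_1\cdots f_j)$. For a finitely generated torsion-free $R$-module $M$, the conditions $M\in\operatorname{add}U$, $\operatorname{Ext}^1(M,U)=0$ and $\operatorname{Ext}^1(U,M)=0$ are equivalent.

This applies to the completed stalks of each $G_i$. All local assertions below may be checked after completion.

The syzygy of $S/(f_1\cdots f_j)$ is $S/(f_{j+1}\cdots f_r)$. So the syzygy operation $\Omega$ locally takes $\operatorname{add}G_i$ to $\operatorname{add}G_{i\pm1}$. By dimension shifting, $\mathcal Ext^e(G_i,G_j)=0$ when $e>0$ and $e+i-j$ is odd. This gives the first of two properties. The second follows from the triangle $R^a\to M\to\Omega M[1]$.

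**(P1)** The sheaves $\mathcal Ext^0(T_i,T_j[\pm1])$ are torsion-free.

**(P2)** Locally, if $\mathcal H^i(Y)=0$, every morphism from an object of $\operatorname{add}T_i$ to $Y$ factors through $\operatorname{add}T_{i-1}$.

**Lemma 4.2.** *Let $W\in D^b(\operatorname{coh}C)$. Suppose $\mathcal Ext^0(T_i,W)$ and $\mathcal Ext^0(W,T_i)$ are torsion-free for all $i$. Then $W\cong\bigoplus_iW^i[-i]$, with $W^i$ locally in $\operatorname{add}G_{i+1}$.*

*Proof.* Let $H=\mathcal H^j(W)$ be the top cohomology sheaf, and put $W'=\tau_{\le j-1}W$. The sheaf $H$ is a summand of $\mathcal Ext^0(T_j,W)$, so it is torsion-free. The triangle $W'\to W\to H[-j]$ and the vanishing of negative Ext sheaves give injections

$$\mathcal Ext^1(H,G_{j-1})\hookrightarrow\mathcal Ext^0(W,T_{j-1}),\qquad\mathcal Ext^0(T_j,W')\hookrightarrow\mathcal Ext^0(T_j,W).$$

Both sources vanish generically, so both are zero.

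By [BIKR], the first vanishing shows that $H$ is locally in $\operatorname{add}G_{j-1}=\operatorname{add}G_{j+1}$. By (P2) and the second vanishing, the connecting map $H[-j-1]\to W'$ is locally zero. By (1), it lies in $H^1$ of the torsion sheaf $\mathcal Ext^0(H[-j],W')$, so it is zero. Thus $W\cong W'\oplus H[-j]$, and we conclude by induction. ∎

### Proof of Theorem 4.1

Choose a finite map $C\to\mathbb P^1$. Apply Section 2 with $G=G_0\oplus G_1\oplus G_0^\vee\oplus G_1^\vee$, where $(-)^\vee=\mathcal Hom(-,\mathcal O_C)$. Let $X\in D^b(\operatorname{coh}C)$.

*Step 1.* Form the triangle $Q\to X\to Y$ of (3), using the sheaves $G_i$, the torsion submodules, and $n=0$. Then $\mathcal H^i(Y)\ge-c$, and $Q\to X$ is generically zero.

For every $i$, the image of $\mathcal Ext^0(T_i,Q)\to\mathcal Ext^0(T_i,X)$ is exactly the torsion subsheaf. For $i\in I$ this is Lemma 2.4(a). For $i<\min I$ the target is zero. For $i\ge\max I$ we have $\mathcal H^i(X)=0$, so the target is torsion, and surjectivity follows from the case $i=\max I$ by induction using (P2).

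The long exact sequence and (P1) now show that $\mathcal Ext^0(T_i,Y)$ is torsion-free for all $i$. This argument works for any value of $n$.

*Step 2.* As $C$ is Gorenstein, $\mathbb D=R\mathcal Hom(-,\mathcal O_C)$ is a duality on $D^b(\operatorname{coh}C)$. The sheaf $G_{-i}^\vee$ is locally isomorphic to $G_i$. So we may apply Step 1 to $\mathbb DY$, with $G_{-i}^\vee$ in place of $G_i$ and with $n=8c$. Dualizing back gives a triangle

$$W\to Y\to P\to W[1]$$

with the following properties:

* $P$ is a finite sum of objects $T_i(-8c)$, and $Y\to P$ is generically zero;
* every $\mathcal Ext^0(W,T_i)$ is torsion-free;
* every $\mathcal H^i(\mathbb DW)$ is $\ge7c$.

Consider the exact sequence

$$\mathcal Ext^0(T_i,Y[-1])\to\mathcal Ext^0(T_i,P[-1])\to\mathcal Ext^0(T_i,W)\to\mathcal Ext^0(T_i,Y).$$

The second term is torsion-free by (P1), and the fourth by Step 1. The first map is generically zero, hence zero. So $\mathcal Ext^0(T_i,W)$ is torsion-free.

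*Step 3.* By Lemma 4.2, $W\cong\bigoplus W^i[-i]$ with $W^i$ locally in $\operatorname{add}G$. The sheaf $(W^i)^\vee=\mathcal H^{-i}(\mathbb DW)$ is a quotient of a sum of copies of $\mathcal O_C(7c)$. Hence $W^i$ embeds in a sum of copies of $\mathcal O_C(-7c)$, and $W^i\le-6c$.

Since $\mathcal H^i(Y)\ge-c$, Lemma 2.3 factors $W\to Y$ through a sum of shifts of $G(-4c)$. The dual of Lemma 1.1 gives $Y\in\langle G(-4c)\oplus G(-8c)\rangle_2$. Therefore

$$X\in\langle G\oplus G(-4c)\oplus G(-8c)\rangle_3.\qquad∎$$

## 5. The lower bound

The proof of the next lemma cuts a cone according to cohomological degree. A similar cut appears in [LO, §3].

**Lemma 5.1.** *Let $R$ be a noetherian ring with $D^b(\operatorname{mod}R)=\langle E\rangle_2$. Then every finitely generated module $M$ lies in $\langle E\rangle_1$ in $D_{sg}(R)$.*

*Proof.* Shift $E$ so that its cohomology lies in degrees $[0,e]$, and put $a=-2e-1$. Let $P$ be the brutal truncation to degrees $[a-1,0]$ of a resolution of $M$ by finite free modules. There is a triangle

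$$A\to P\to M\xrightarrow{\kappa}A[1]$$

with $A$ concentrated in degree $a-1$. The map $\kappa$ is invertible in $D_{sg}(R)$.

By hypothesis, $P$ is a retract of $Y=\operatorname{Cone}(Q'\to Q)$, where $Q'$ and $Q$ are finite sums of objects $E[-i]$. Write $Q'=Q_1'\oplus Q_2'$ and $Q=Q_1\oplus Q_2$. Here $Q_1'$ collects the summands with $i\le a$, and $Q_1$ collects those with $i\le a+e$.

The component $Q_1'\to Q_2$ is zero for degree reasons. Represent $E$ by a projective resolution and this component by the zero chain map. Put $Y_r=\operatorname{Cone}(Q_r'\to Q_r)$ for $r=1,2$. Then $Y_1$ is a subcomplex of $Y$ with quotient $Y_2$. The connecting map $\theta\colon Y_2\to Y_1[1]$ comes from the component $Q_2'\to Q_1$, so it factors through $Q_1[1]$.

We have $Y_1\in D^{\le-1}$ and $Y_2\in D^{\ge a}$. Hence $\operatorname{Hom}(A,Y_2)=0=\operatorname{Hom}(Y_1,M)$. So the maps $P\to Y\to P$ extend to morphisms of triangles. Denote the resulting maps by

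$$\beta\colon M\to Y_2,\qquad\beta'\colon Y_2\to M,\qquad\alpha'\colon Y_1\to A.$$

The endomorphism $\beta'\beta$ of $M$ is the identity on $H^0$, so it is the identity. Thus $\kappa=\kappa\beta'\beta=\alpha'[1]\,\theta\beta$ factors through $Q_1[1]$. Hence $M$ is a retract of $Q_1[1]$ in $D_{sg}(R)$. ∎

**Lemma 5.2.** *Let $R$ be a Gorenstein local ring. If all maximal Cohen–Macaulay (MCM) modules lie in $\langle E\rangle_1\subset D_{sg}(R)$, then there are only countably many of them up to isomorphism.*

*Proof.* By [Bu], $D_{sg}(R)$ is the stable category of MCM modules. Represent $E[i]$ by an MCM module $M_i$. Every MCM module is then a summand of a finite sum of copies of $R$ and the $M_i$. By the Krull–Schmidt theorem over $\widehat R$, there are only countably many possible completions. A finitely generated module is determined by its completion. ∎

**Proof of Theorem B.** We use two classical facts about the local ring $R$ of a complex curve at a singular point.

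* If $R$ is Gorenstein, it has finite Cohen–Macaulay type exactly when the singularity is ADE [GK, He].
* If $R$ has infinite Cohen–Macaulay type, it has uncountably many non-isomorphic MCM modules [LW, Chapter 4].

If all singularities are ADE, Theorem A gives $\operatorname{Rdim}C=1$.

Conversely, let $C$ be Gorenstein with $\operatorname{Rdim}C=1$. Localization $D^b(\operatorname{coh}C)\to D^b(\operatorname{mod}\mathcal O_{C,p})$ is essentially surjective. By Lemmas 5.1 and 5.2, each $\mathcal O_{C,p}$ has only countably many MCM modules. So every singularity is ADE. This proves part 1. Part 2 follows from part 1 and Theorem 4.1. ∎

## 6. Minimally elliptic singularities and Fukaya categories

Let $(R,\mathfrak m)$ be as in Theorem C, and let $\pi\colon Y\to\operatorname{Spec}R$ be a projective resolution. By Laufer [La], minimal ellipticity means that the normal ring $R$ is Gorenstein and $H^1(\mathcal O_Y)\cong\mathbb C$. The fibres of $\pi$ have dimension at most one, so $H^2$ vanishes on coherent sheaves on $Y$. Choose a very ample $\mathcal O_Y(1)$ with $H^1(\mathcal O_Y(j))=0$ for all $j\ge1$.

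**Proof of Theorem C.** Every object of $D_{sg}(R)$ is represented by an MCM module $M$ without free summands. As in Kahn's work [Ka], consider the vector bundle $\mathcal M=(\pi^*M)^{\vee\vee}$.

*Step 1: $\mathcal M\in\langle\mathcal O_Y(-2)\oplus\mathcal O_Y(-4)\rangle_2$.* This follows the first half of Orlov's Main Lemma.

The sheaf $\pi^*M$ is globally generated, and $\pi^*M\to\mathcal M$ has cokernel of finite length. Hence $H^1(\mathcal M(1))=0$, so $\mathcal M$ is $2$-regular in the sense of Castelnuovo and Mumford. Thus $\mathcal M(2)$ is globally generated, and

$$H^0(\mathcal M(2))\otimes H^0(\mathcal O_Y(1))\to H^0(\mathcal M(3))$$

is surjective.

Generators of the $R$-module $H^0(\mathcal M(2))$ give an exact sequence

$$0\to U\to\mathcal O_Y(-2)^a\to\mathcal M\to0.$$

The surjectivity above and $H^1(\mathcal O_Y(1))=0$ give $H^1(U(3))=0$. So $U$ is $4$-regular, and is a quotient of some $\mathcal O_Y(-4)^b$.

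The complex $\mathcal O_Y(-4)^b\to\mathcal O_Y(-2)^a$ has cokernel $\mathcal M$. Call its kernel $U'$. Since

$$\operatorname{Ext}^2(\mathcal M,U')=H^2(\mathcal M^\vee\otimes U')=0,$$

the bundle $\mathcal M$ is a direct summand of this complex.

*Step 2: $M$ is a direct summand of $R\pi_*\mathcal M$.* Let $\omega_Y=\pi^!R$, a line bundle. Apply $R\operatorname{Hom}_R(-,R)$ to the triangle $R\to R\pi_*\mathcal O_Y\to\mathbb C[-1]$. Grothendieck duality gives an exact sequence $0\to\pi_*\omega_Y\to R\to\mathbb C$. Thus $\mathfrak m\subset\pi_*\omega_Y\subset R$.

The dual of the natural map $M\to R\pi_*\mathcal M$ is a morphism

$$\gamma\colon K=R\operatorname{Hom}_Y(\mathcal M,\omega_Y)\longrightarrow R\operatorname{Hom}_R(M,R)=\operatorname{Hom}_R(M,R).$$

On $H^0$ it is the inclusion

$$\operatorname{Hom}(\mathcal M,\omega_Y)=\operatorname{Hom}(\pi^*M,\omega_Y)=\operatorname{Hom}(M,\pi_*\omega_Y)\subset\operatorname{Hom}(M,R).$$

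This is an equality: $M$ has no free summand, so every map $M\to R$ lands in $\mathfrak m$. Since $K\in D^{\ge0}$, the truncation map $H^0(K)\to K$ gives a section of $\gamma$. Dualizing again proves the claim.

Steps 1 and 2 show that

$$D_{sg}(R)=\langle R\pi_*(\mathcal O_Y(-2)\oplus\mathcal O_Y(-4))\rangle_2.$$

*Step 3: the dimension is not zero.* The class group of $R$ is the quotient of $\operatorname{Pic}Y$ by the classes of the finitely many exceptional curves. The group $\operatorname{Pic}Y$ is the limit of the Picard groups of the thickenings of the exceptional divisor. By the exponential sequences on these thickenings, it contains the quotient of $H^1(\mathcal O_Y)=\mathbb C$ by a countable subgroup.

So $R$ has uncountably many reflexive modules of rank one. These are MCM, and Lemma 5.2 gives $\operatorname{Rdim}D_{sg}(R)\ge1$. ∎

**Proof of Corollary D.** Let $V\subset\mathbb C^3$ be the surface

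$$x^{2g+1}+y^{2g+1}+z^{2g+1}=xyz.$$

Let $\mu=\mathbb Z/(2g+1)$ act on it with weights $(1,1,2g-1)$. Seidel [Se] for $g=2$, and Efimov [Ef] for $g\ge3$, proved that $D^\pi\mathcal F(\Sigma_g)$ is equivalent to the idempotent completion of the equivariant singularity category $D_{sg}^\mu(V)$.

Consider the forgetful and induction functors between $D_{sg}^\mu(V)$ and $D_{sg}(V)$. Every object on either side is a summand of its image under the composite functor. So the two idempotent completions have the same Rouquier dimension.

The origin is the only singular point of $V$. By [KMV, Appendix A], the idempotent completion of $D_{sg}(V)$ is therefore $D_{sg}(\widehat{\mathcal O}_{V,0})$. This singularity is the cusp $T_{2g+1,2g+1,2g+1}$, which is minimally elliptic [La]. Theorem C now applies. ∎
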